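\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf\large #1}\par\nopagebreak\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}

\title{The Karpelevich--Mostow Theorem Holds up to Quarter Pinching and No Further}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a connected semisimple Lie group with finite center, acting isometrically on a complete simply connected manifold with sectional curvatures in $[-4,-1]$, has a totally geodesic orbit. For every $\epsilon>0$ this is false for the interval $[-4-\epsilon,-1]$. Moreover, every simple Lie group of real rank one acts on some pinched negatively curved Hadamard manifold with no totally geodesic orbit. In particular all these groups, including $Sp(n,1)$ and $F_4^{-20}$, have exotic CAT$(-1)$ model spaces of finite dimension.
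\end{abstract}

\sect{Section 0. Introduction.}

Let $M$ be a Hadamard manifold, that is, a complete simply connected Riemannian manifold with sectional curvature $\sec\leq0$. Let $G$ be a connected semisimple Lie group with finite center, and let $K$ be a maximal compact subgroup. An action of $G$ on $M$ will always mean a continuous, hence smooth, action by isometries. By Cartan's theorem, $K$ fixes a point in every nonempty closed convex invariant subset of $M$. The orbit of such a point is an equivariant image of the symmetric space $G/K$, and we ask whether one of these orbits is totally geodesic. (A fixed point counts as a totally geodesic orbit. Totally geodesic submanifolds are understood to be connected and complete, so they are closed and convex.)

If $M$ is a symmetric space of noncompact type, the answer is yes. This is the classical theorem of Karpelevich \cite{Ka} and Mostow \cite{Mos}; a geometric proof is given in \cite{DO}. It is the result that turns homomorphisms of semisimple groups into totally geodesic maps, and so turns algebraic superrigidity into geometric superrigidity. We recall what is known for more general spaces.

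\head{Remarks.}

\head{A.} One has to exclude fixed points at infinity. For noncompact $G$, the warped product $\R\times_{e^t}(G/K)$ is a Hadamard manifold in which every orbit is a horosphere. Its curvature is not bounded below.

\head{B.} If $G$ is simple, has real rank at least two, and fixes no point at infinity, then the answer is yes. Indeed, the energy density of the orbit map is then a proper convex function on the fixed set of $K$, and at a minimum the orbit map is harmonic. The group $G$ has a cocompact lattice \cite{Bo}. By the theorem of Mok, Siu and Yeung \cite{MSY} (see also \cite{JY}), a harmonic map $G/K\to M$ equivariant under such a lattice is totally geodesic.

\head{C.} Caprace and Monod proved that a geodesically complete proper CAT$(0)$ space with a cocompact action of a noncompact simple Lie group is the symmetric space, up to scale \cite{CM1}. They asked what happens without geodesic completeness \cite{CM2}. Monod and Py \cite{MP} found exotic proper CAT$(-1)$ spaces on which $SO_0(n,1)$ acts cocompactly and minimally, that is, with no proper nonempty closed convex invariant subset. These are infinite-dimensional convex subsets of the infinite-dimensional real hyperbolic space. So they do not give actions on Hadamard manifolds. Their method also cannot apply to $Sp(n,1)$, $n\geq2$, or to $F_4^{-20}$, because these groups have property (T).

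\medskip
This leaves the question for groups of rank one acting on Hadamard manifolds, and in particular on manifolds of pinched negative curvature. To our knowledge it has been open even for $PSL_2(\R)$. We show that the answer depends on the pinching, and we find the exact constant.

\head{Theorem 1.} {\it
\begin{enumerate}
\item[{\rm(a)}] Let $M$ be a Hadamard manifold with $-4\leq\sec\leq-1$. Every action on $M$ of a connected semisimple Lie group with finite center has a totally geodesic orbit.
\item[{\rm(b)}] For every $n\geq2$ and $\epsilon>0$, the group $G=SO_0(n,1)$ acts properly and non-transitively on a Hadamard manifold $M$ with $-4-\epsilon\leq\sec\leq-1$, in such a way that the only $G$-invariant totally geodesic submanifold is $M$ itself. In particular no orbit is totally geodesic.
\end{enumerate}}

By a {\it rank one group} we mean a connected simple Lie group of real rank one with trivial center.

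\head{Addendum.} {\it Part {\rm(b)} holds for every rank one group $G$, if $4+\epsilon$ is replaced by a suitable constant $\Lambda(G)$.}

\head{Corollary 1.} {\it Every rank one group acts properly, cocompactly and minimally on a continuum of finite-dimensional proper CAT$(-1)$ spaces, no two of which are equivariantly homothetic and none of which is homothetic to a symmetric space.}

\medskip
The theorem also has a consequence in higher rank. Recall that an irreducible lattice in a product of at least two noncompact simple groups projects densely to each factor.

\head{Corollary 2.} {\it Let $G=G_1\times\dots\times G_k$, $k\geq2$, be a product of connected noncompact simple Lie groups with trivial center, where $G_1$ has rank one. Let $\Gamma\subset G$ be an irreducible lattice. Then $\Gamma$ acts properly, with no fixed point at infinity, on a Hadamard manifold $M$ of bounded curvature for which there is no $\Gamma$-equivariant totally geodesic map $G/K\to M$.}

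\medskip
Several comments are in order.

\head{1.} The manifold in (b) has dimension $n+\frac{n(n+1)}2-1$, which is $4$ for $SO_0(2,1)=PSL_2(\R)$. Replacing $(M,g)$ by $(\R\times M,\,dt^2+\cosh^2t\cdot g)$ keeps the curvature bounds and creates no totally geodesic orbit. So the constant in (a) is optimal in every dimension $\geq4$.

\head{2.} For complex, quaternionic and Cayley hyperbolic spaces, (a) is close to the rigidity theorems for harmonic maps of Hern\'andez \cite{He}, Yau and Zheng \cite{YZ} and Corlette \cite{Co}. Those theorems rest on Bochner formulas that are not available for real hyperbolic space. Our proof treats all groups at once by reducing to $\mathfrak{sl}_2(\R)$. It uses a highest weight of the isotropy representation, and so needs $\dim M<\infty$. By Remark C this cannot be avoided.

\head{3.} Monod's superrigidity theorem \cite{Mon} extends suitable actions of irreducible cocompact lattices to the ambient group $G$. The action in Corollary 2 does extend to $G$. What fails is the further step from an action of $G$ to a totally geodesic map.

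\head{4.} We have not determined the best constant $\Lambda(G)$ for the rank one groups other than $SO_0(n,1)$. By (a), it is at least $4$.

\medskip
Theorem 1 rests on two more specific results. The first concerns metrics on homogeneous vector bundles, and needs some notation.

Let $G$ be a rank one group. Give $B=G/K$ the invariant metric $\bar g$ whose largest sectional curvature is $-1$. Let $Q$ be an orthogonal representation of $K$ of finite dimension at least two, and let $\pi:E=G\times_KQ\to B$ be the associated Euclidean vector bundle. It carries the canonical $G$-invariant connection, whose curvature we denote by $F$. Put
$$f=\tfrac12\sup\{\,\|F(X,Y)\|\ :\ X,Y\text{ orthonormal for }\bar g\,\},$$
where $\|\cdot\|$ is the operator norm. Let $r:E\to[0,\infty)$ be the fiberwise norm, and let $g_S$ be the round metric on the unit sphere of a fiber. Given $L\geq1$ and a smooth even function $a\geq1$, define
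$$g_{a,L}=a(r)^2\,\pi^*\bar g\ \oplus\ \bigl(dr^2+b(r)^2g_S\bigr),\qquad b(r)=\frac{\sinh Lr}{L}.$$
The two summands are the metrics on the horizontal and vertical spaces, which we declare orthogonal. Each fiber is a hyperbolic space of curvature $-L^2$. The metric is smooth and $G$-invariant. It is complete, since $\pi$ and $r$ are $1$-Lipschitz.

\head{Theorem 2.} {\it
\begin{enumerate}
\item[{\rm(i)}] If $B$ is real hyperbolic and $f\leq1$, then for $a=\cosh2r$ the metric $g_{a,1}$ satisfies $-4\leq\sec\leq-1$.
\item[{\rm(ii)}] For any $B$ and $E$, if $L$ is large and $a=\cosh Lr$, then $g_{a,L}$ has bounded curvature and $\sec\leq-1$.
\end{enumerate}}

Part (ii) is a homogeneous version of Anderson's construction of negatively curved metrics on vector bundles \cite{A}, and the use of warped connection metrics is taken from there. The sharp bounds in (i) are what Theorem 1(b) requires.

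\head{Theorem 3.} {\it Let $M$ be a Hadamard manifold with $-4\leq\sec\leq-1$. Let $X,Y,T$ be nonzero Killing fields on $M$ with
$$[X,Y]=T,\qquad[T,X]=-Y,\qquad[T,Y]=X,$$
and assume that $T$ has a zero. Then $T$ has a zero $p$ at which $X\neq0$ and
$\nabla_XX=\nabla_XY=\nabla_YY=0$.}

\medskip
These bracket relations define $\mathfrak{sl}_2(\R)$, with $T$ spanning the compact part of a Cartan decomposition.

Section 1 derives Theorem 1, the Addendum and the Corollaries from Theorems 2 and 3. These two theorems are proved in Sections 2 and 3, which are independent of each other. Throughout, $R(\xi,\zeta)=[\nabla_\xi,\nabla_\zeta]-\nabla_{[\xi,\zeta]}$, and we abbreviate $\la R(\xi,\zeta)\xi',\zeta'\ra$ to $(\xi,\zeta,\xi',\zeta')$. So an orthonormal pair $\xi,\zeta$ has sectional curvature $(\xi,\zeta,\zeta,\xi)$.

\sect{Section 1. Proof of Theorem 1 and the Corollaries.}

In this section Theorems 2 and 3 are taken for granted. We write $\fg=\fk\oplus\fp$ for the Cartan decomposition and $\theta$ for the Cartan involution. The facts we use about restricted roots are in \cite{Kn}, Ch.~VI.

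\head{Proof of Theorem 1(a).} After dividing by the kernel of the action, we can identify $\fg$ with a Lie algebra of Killing fields on $M$. The group $K$ is compact and connected, and it fixes a point. If $\fp=0$ there is nothing more to prove. Otherwise let $\fa\subset\fp$ be a maximal abelian subspace.

Let $e\neq0$ be a vector in a restricted root space. The elements $e$, $\theta e$ and $[e,\theta e]$ span a copy of $\mathfrak{sl}_2(\R)$. It has a basis $X_e,Y_e,T_e$ with the brackets of Theorem 3, where $X_e\in\fa$ is a multiple of $[e,\theta e]$ and $T_e\in\fk$ is a multiple of $e+\theta e$. Since $K$ fixes a point, $T_e$ has a zero. Theorem 3 gives a zero $p_e$ of $T_e$ at which $X_e\neq0$ and $\nabla_{X_e}X_e=0$. So the flow of $X_e$ translates a geodesic line $c_e$ through $p_e$.

The orbits of this flow are unbounded, so it translates every line that it preserves. Two such lines are at finite Hausdorff distance, hence equal, because $\sec\leq-1$. Thus $c_e$ is the only line preserved by the flow of $X_e$. As $\fa$ is abelian, $\exp\fa$ preserves $c_e$. It follows that all the $c_e$ are the same line $c$, and that $c$ is the only line preserved by $\exp\fa$.

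The normalizer $N$ of $\fa$ in $K$ therefore preserves $c$. Being compact, it fixes a point $q\in c$. The element $\exp(\pi T_e)$ lies in $N$ and sends $X_e$ to $-X_e$. So it reverses $c$, and has exactly one fixed point on $c$. It fixes both $p_e$ and $q$, hence $p_e=q$ for every $e$.

Now $\fk$ is spanned by the Lie algebra of $N$ and the elements $T_e$. So $K$ fixes $q$. For $Z\in\fa$ we have $\nabla_ZZ=0$ at $q$, since the flow of $Z$ moves $q$ along $c$ with constant speed. Every element of $\fp$ is conjugate under $K$ to an element of $\fa$. Hence $\nabla_ZZ=0$ at $q$ for all $Z\in\fp$. The values at $q$ of these fields form the tangent space of the orbit $Gq$. So the second fundamental form of $Gq$ vanishes at $q$, and by homogeneity it vanishes everywhere.\done

\head{Proof of Theorem 1(b) and the Addendum.} Let $G$ be a rank one group. Let $E$ be the bundle of trace-free symmetric bilinear forms on $B=G/K$. Its canonical connection is the one induced by the Levi-Civita connection of $\bar g$. The action of $G$ on $E$ is proper and not transitive. The group $K$ fixes only the base point of $B$, and it acts irreducibly on $\fp$, so it preserves no nonzero trace-free symmetric form. Therefore

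\medskip
\noindent{\bf(1.1)} {\it $K$ has exactly one fixed point $o$ in $E$, and the orbit $Go$ is the zero section.}
\medskip

Suppose first that $G=SO_0(n,1)$. For orthonormal $X,Y$, the curvature endomorphism of $B$ has its eigenvalues in $\{0,\pm i\}$. The skew operator $F(X,Y)$ is the induced derivation on symmetric forms, so its eigenvalues lie in $\{0,\pm i,\pm2i\}$. Thus $f\leq1$, and we let $g$ be the metric of Theorem 2(i). For the other groups we let $g$ be a metric as in Theorem 2(ii).

We now bend the zero section. Choose a smooth function $\beta$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[\frac12,\infty)$. A point $s\in E$ is itself a symmetric form on $T_{\pi(s)}B$. So we can define a symmetric tensor $\tau$ on $E$ by
$$\tau_s(\xi,\zeta)=\beta(r(s))\;s(\pi_*\xi,\pi_*\zeta).$$
Put $g_\delta=g+\delta\tau$. The tensor $\tau$ is smooth and $G$-invariant, and $G$ acts cocompactly on its support. Hence, for small $\delta$, $g_\delta$ is a complete $G$-invariant Riemannian metric, and its sectional curvatures converge uniformly to those of $g$ as $\delta\to0$. Fix a small $\delta\neq0$ and multiply $g_\delta$ by a suitable constant close to $1$. Since $E$ is contractible, we obtain a Hadamard manifold $M$ with the required curvature bounds.

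Horizontal and vertical vectors are orthogonal for $g_\delta$. So the normal space of the zero section at $o$ is the fiber of $E$ through $o$. Let $X,Y$ be horizontal lifts of vector fields on $B$. Let $V$ be a vertical field whose value at $o$ is the form $s$. The fields $[X,V]$ and $[Y,V]$ are vertical, $[X,Y]$ is tangent to the zero section, and $a'(0)=0$. So Koszul's formula gives, at $o$,
\begin{equation}
g_\delta(\nabla_XY,V)=-\tfrac12\,V\bigl(g_\delta(X,Y)\bigr)=-\tfrac\delta2\,s(X,Y).\tag{1.2}
\end{equation}
Thus no nonzero normal vector is orthogonal to all values of the second fundamental form. In other words, these values span the normal space.

Let $Z$ be a $G$-invariant totally geodesic submanifold of $M$. It contains a fixed point of $K$, so by (1.1) it contains the zero section. Then $T_oZ$ contains the tangent space of the zero section and the values of its second fundamental form. Hence $T_oZ=T_oM$, and $Z=M$.\done

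\head{Proof of Corollary 1.} We keep the notation of the last proof. Near the hypersurface $r=1$ we have $g_\delta=g$, and the principal curvatures of this hypersurface are $a'/a>0$ and $b'/b>0$. So the disc bundle $D=\{r\leq1\}$ is convex for all small $\delta$. The group $G$ acts cocompactly on $D$.

Let $C_\delta\subset D$ be the closed $g_\delta$-convex hull of the zero section. After rescaling, it is a finite-dimensional proper CAT$(-1)$ space with a proper cocompact action of $G$. The action is minimal, since by (1.1) every nonempty closed convex invariant set contains the zero section. Let $\delta\neq0$. If $C_\delta$ were homothetic to a symmetric space, it would be an invariant totally geodesic submanifold different from $M$, and we have just excluded this.

To tell the spaces apart, fix $0\neq X\in\fp$. Put $\gamma=\exp X$ and
$$\rho(\delta)=\lim_{j\to\infty}\frac{d_\delta(o,\gamma^jo)}{j\;d_\delta(o,\gamma o)}\leq1,$$
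where $d_\delta$ is the distance of $g_\delta$. By (1.1), $\rho(\delta)$ depends only on the equivariant homothety class of $C_\delta$. It is continuous in $\delta$, because the bi-Lipschitz constant between $g_\delta$ and $g_{\delta'}$ tends to $1$ as $\delta'\to\delta$. The zero section is totally geodesic for $g_0$, so $\rho(0)=1$.

Conversely, suppose that $\rho(\delta)=1$. Then $o$ lies on the unique axis of $\gamma$, and this axis is preserved by $\exp(\R X)$. So $t\mapsto\exp(tX)o$ is a geodesic. By (1.2), $\delta\,s(X,X)=0$ for every trace-free $s$, which forces $\delta=0$. Hence $\rho$ takes a continuum of values for small $\delta\neq0$.\done

\head{Proof of Corollary 2.} Let $M_1$ be the manifold that the Addendum provides for $G_1$. For $i\geq2$ let $M_i$ be the symmetric space of $G_i$. Then $\Gamma$ acts properly on $M=M_1\times\dots\times M_k$, which has bounded curvature.

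If $\Gamma$ fixed a point at infinity of $M$, it would fix a point at infinity of some $M_i$, and by density so would $G_i$. A maximal compact subgroup of $G_i$ would then fix a ray pointwise. But it has only one fixed point in $M_i$.

Suppose there is an equivariant totally geodesic map $G/K\to M$, and let $\varphi$ be its first component. The image of $\varphi$ is a totally geodesic submanifold of $M_1$. It is invariant under $\Gamma$, hence under $G_1$, and so it equals $M_1$. The differential of $\varphi$ is parallel and onto, and it intertwines the curvature tensors. Therefore $M_1$ has parallel curvature, and is a symmetric space of noncompact type. By the theorem of Karpelevich and Mostow, $G_1$ has a totally geodesic orbit in $M_1$. This contradicts the choice of $M_1$.\done

\sect{Section 2. Proof of Theorem 2.}

We begin with an estimate for the sectional curvature of an arbitrary plane. By continuity it is enough to work where $r>0$. Inner products and lengths refer to $g_{a,L}$. Put
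$$t=\frac{fb}{a^2},\qquad\nu=\max\Bigl\{\frac1{a^2},\ \frac1a\Bigl|\Bigl(\frac ba\Bigr)'\Bigr|\Bigr\}.$$
Let $h=a^{-1}\,\mathrm{Hess}\,a$, where the Hessian is taken in the fiber. Its eigenvalues are $a''/a$ in the radial direction and $a'b'/(ab)$ in the other directions.

Every tangent plane has an orthonormal basis $X+V$, $Y+W$, where $X,Y$ are horizontal, $V,W$ are vertical, and $\la X,Y\ra=0$. To find it, diagonalize the squared length of the horizontal part. Then also $\la V,W\ra=0$. Define nonnegative numbers $p,q,w$ by
$$p=|X||Y|,\qquad q=|V||W|,\qquad w^2=|X|^2|W|^2+|Y|^2|V|^2.$$
They satisfy
\begin{equation}
p^2+q^2+w^2=1,\qquad2pq\leq w^2.\tag{2.1}
\end{equation}
Let $-\kappa$ be the $\bar g$-curvature of a plane containing $\pi_*X$ and $\pi_*Y$. Then $1\leq\kappa\leq4$, and $\kappa=1$ if $B$ is real hyperbolic.

\head{Lemma 2.2.} {\it The sectional curvature of the plane satisfies
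$$-\sec=\frac{\kappa+a'^2}{a^2}\,p^2+L^2q^2+h(W,W)|X|^2+h(V,V)|Y|^2+e_1-e_2+e_3,$$
where $\ 0\leq e_1\leq3t^2p^2$, $\ 0\leq e_2\leq2t^2w^2$ and $\ |e_3|\leq(6f\nu+8t^2)\,pq$.}

\head{Proof.} Extend horizontal vectors to horizontal lifts of vector fields on $B$. Let $A(X,Y)$ be half the vertical part of $[X,Y]$. On a fiber it is, up to sign, the linear vector field $v\mapsto\frac12F(X,Y)v$. For vertical $V$, define a skew endomorphism $A_V$ of the horizontal space by $\la A_VX,Y\ra=\la A(X,Y),V\ra$. For all horizontal $X,Y$ we have $\|F(X,Y)\|\leq2f|X||Y|/a^2$. Hence
\begin{equation}
|A(X,Y)|\leq t|X||Y|,\qquad|A_VX|\leq t|V||X|.\tag{2.3}
\end{equation}

The map $[\gamma,v]\mapsto[\theta(\gamma),v]$ is an isometry of $E=G\times_KQ$. It fixes the fiber over the base point, and acts there as $-1$ on horizontal vectors. By homogeneity, all fibers are totally geodesic, and every component of the curvature tensor with an odd number of horizontal entries is zero. Koszul's formula gives
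\begin{equation}
\nabla_VX=V(\log a)\,X-A_VX.\tag{2.4}
\end{equation}
We compute the remaining components.

\medskip
{\it Four vertical or four horizontal entries.} Clearly $(V,W,W,V)=-L^2q^2$. A level set of $r$ maps onto $(B,a^2\bar g)$ by a Riemannian submersion, and its shape operator is $a'/a$ on horizontal vectors. O'Neill's formula \cite{ON} and the Gauss equation give
$$(X,Y,Y,X)=-\frac{\kappa+a'^2}{a^2}\,p^2-3|A(X,Y)|^2.$$
We put $e_1=3|A(X,Y)|^2$.

\medskip
{\it The symmetric mixed part.} The flow of $X$ maps fibers isometrically to fibers. So $X$ is a Jacobi field along the geodesic in a fiber with velocity $V$, and $|X|$ is a constant multiple of $a$ along this geodesic. Denote derivatives along it by dots. By (2.4),
$$(X,V,V,X)=|\dot X|^2-\tfrac12\bigl(|X|^2\bigr)^{\cdot\cdot}=|A_VX|^2-h(V,V)|X|^2.$$
The expression $S(X,Y;V,W)=\frac12\bigl[(X,V,W,Y)+(X,W,V,Y)\bigr]$ is symmetric in $X,Y$ and in $V,W$. So polarization gives, for all arguments,
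$$S(X,Y;V,W)=\tfrac12\la A_VX,A_WY\ra+\tfrac12\la A_WX,A_VY\ra-h(V,W)\la X,Y\ra.$$

\medskip
{\it The skew mixed part.} Along a fiber, horizontal lifts trivialize the horizontal bundle. By (2.4) its connection form is $d\log a-\alpha$, where $\alpha(V)=A_V$. Therefore
$$(V,W,X,Y)=c-\Delta,$$
where $\Delta=\la d\alpha(V,W)X,Y\ra$ and
$$c=\la[A_V,A_W]X,Y\ra=\la A_VX,A_WY\ra-\la A_WX,A_VY\ra.$$
By (2.3), $|c|\leq2t^2pq$.

To estimate $\Delta$, write the points of the fiber as $r\omega$, with $\omega$ a unit vector. Put $y=(b/a)\,\omega$ and $\Phi=F(X,Y)$, and let a dot between vectors denote the Euclidean product of the fiber. Since $\Phi$ is skew, we have the identity of $1$-forms
$$\bar g(\alpha X,Y)=a^{-2}\la A(X,Y),\,\cdot\,\ra=\pm\tfrac12(b/a)^2\,\Phi\omega\cdot d\omega=\pm\tfrac12\,\Phi y\cdot dy.$$
Taking the exterior derivative and multiplying by $a^2$, we get
$$\Delta=\pm a^2\;\Phi\,dy(V)\cdot dy(W).$$
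The map $dy$ has singular value $|(b/a)'|$ in the radial direction and $1/a$ in the others. So it multiplies areas by at most $\nu$. Hence $|\Delta|\leq a^2\|\Phi\|\,\nu q\leq2f\nu\,pq$.

\medskip
{\it The sum.} In the expansion of $(X+V,Y+W,Y+W,X+V)$, the terms with exactly two horizontal entries add up to
$$\Sigma=(X,W,W,X)+(Y,V,V,Y)-2(V,W,X,Y)-2(X,W,V,Y).$$
The first Bianchi identity gives $(X,W,V,Y)=S(X,Y;V,W)+\frac12(V,W,X,Y)$. Using $\la X,Y\ra=0$ we obtain
\begin{align*}
\Sigma&=S(X,X;W,W)+S(Y,Y;V,V)-2S(X,Y;V,W)-3(c-\Delta)\\
&=-h(W,W)|X|^2-h(V,V)|Y|^2+|A_WX-A_VY|^2-4c+3\Delta.
\end{align*}
Put $e_2=|A_WX-A_VY|^2$ and $e_3=4c-3\Delta$. The stated bounds follow from (2.3) and the estimates for $c$ and $\Delta$.\done

\head{Proof of Theorem 2(i).} Here $\kappa=L=1$, $a=\cosh2r$ and $b=\sinh r$. The bounds in Lemma 2.2 remain valid when $f$ is increased, so we use them with $f=1$. From $\sinh^2r=(a-1)/2$ and $\cosh^2r=(a+1)/2$ we get
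$$\frac{1+a'^2}{a^2}=4-\frac3{a^2},\qquad\frac{a''}a=4,\qquad\frac{a'b'}{ab}=2+\frac2a,\qquad t^2=\frac{a-1}{2a^4}\leq\frac1{8a^2},$$
and
$$\frac1{a^2}\Bigl|\Bigl(\frac ba\Bigr)'\Bigr|^2=\frac{(a+1)(a-2)^2}{2a^6}\leq\frac1{a^3}.$$
The polynomial $(a+1)(a-2)^2-2a^2=(a-1)(a^2-4a-4)$ is nonpositive for $1\leq a\leq4$. It follows that
$$\nu=\frac1{a^2}\quad\text{if }a\leq4,\qquad\qquad\nu\leq\frac1{2a}\quad\text{if }a\geq4.$$

\head{Claim 2.5.} {\it $\sec\leq-1$.}

\medskip
The eigenvalues of $h$ are at least $2+2/a$. So Lemma 2.2 and (2.1) give
$$-\sec-1\ \geq\ \Bigl(1+\frac2a-2t^2\Bigr)w^2-(6\nu+8t^2)\,pq\ \geq\ \Bigl(1+\frac2a-3\nu-6t^2\Bigr)w^2.$$
If $a\leq4$, then
$$3\nu+6t^2=\frac3{a^2}+\frac{3(a-1)}{a^4}\leq\frac3a\leq1+\frac2a.$$
If $a\geq4$, then $3\nu+6t^2\leq\frac38+\frac3{64}<1$. In both cases the claim follows.

\head{Claim 2.6.} {\it $\sec\geq-4$.}

\medskip
The eigenvalues of $h$ are at most $4$. So Lemma 2.2 and (2.1) give
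$$4+\sec\ \geq\ 3\Bigl(\frac1{a^2}-t^2\Bigr)p^2+3q^2-(6\nu+8t^2)\,pq.$$
This quadratic form in $p,q$ is nonnegative provided that
$$\frac1{a^2}-t^2-\Bigl(\nu+\frac43t^2\Bigr)^2\geq0.$$
Let $a\leq4$. Since $a^{-2}-a^{-4}=2(a+1)t^2$, the left side equals
$$t^2\Bigl(2a+1-\frac8{3a^2}-\frac{16}9t^2\Bigr)\ \geq\ t^2\Bigl(3-\frac83-\frac29\Bigr)\ \geq\ 0.$$
Let $a\geq4$. Then $\nu+\frac43t^2\leq\frac2{3a}$, so the left side is at least $(\frac78-\frac49)a^{-2}>0$. This gives the claim, and with it part (i).\done

\head{Proof of Theorem 2(ii).} Now $a=\cosh Lr$. Both eigenvalues of $h$ equal $L^2$. We have $t\leq f/L$ and $\nu\leq1$, and
$$1\ \leq\ \frac{\kappa+a'^2}{a^2}=\frac{\kappa+L^2\sinh^2Lr}{\cosh^2Lr}\ \leq\ \max\{4,L^2\}.$$
So the curvature is bounded, by Lemma 2.2. The Lemma and (2.1) also give
$$-\sec-1\ \geq\ \Bigl(L^2-1-3f-\frac{6f^2}{L^2}\Bigr)w^2,$$
which is nonnegative for large $L$.\done

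\sect{Section 3. Proof of Theorem 3.}

Let $M,X,Y,T$ be as in Theorem 3. We study the length $\ell$ of $X$ on the zero set of $T$. We show that $\ell$ has a minimum. If the conclusion failed there, the upper curvature bound would force $\ell<1$, while the pinching would force $\ell\geq1$.

\head{I. Weights at a zero of $T$.}

\medskip
For a Killing field $Z$, let $D_Z$ be the skew endomorphism $\xi\mapsto\nabla_\xi Z$. We use Kostant's formula $\nabla_\xi D_Z=R(\xi,Z)$ \cite{Ko}. Differentiating $[Z,Z']=D_{Z'}Z-D_ZZ'$ and applying the first Bianchi identity, we get
\begin{equation}
R(Z,Z')=D_{[Z,Z']}+[D_Z,D_{Z'}].\tag{3.1}
\end{equation}

Let $M_0$ be the zero set of $T$. It is a nonempty totally geodesic submanifold. Fix $p\in M_0$, evaluate all fields at $p$, and put $J=D_T$. Then $T_pM_0=\ker J$. The bracket relations and (3.1) give
\begin{equation}
\begin{gathered}
JX=Y,\qquad JY=-X,\qquad[J,D_X]=D_Y,\qquad[J,D_Y]=-D_X,\\
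R(X,Y)=J+[D_X,D_Y].
\end{gathered}\tag{3.2}
\end{equation}
As $J$ is skew, $X$ and $Y$ are orthogonal to each other and to $M_0$, and they have the same length $\ell=\ell(p)$.

We have $\ell>0$. Otherwise $X$, $Y$ and $T$ all vanish at $p$. A Killing field is determined by its $1$-jet, so by (3.1) the map $Z\mapsto-D_Z$ would embed $\mathfrak{sl}_2(\R)$ in the compact Lie algebra $\mathfrak{so}(T_pM)$, which is impossible.

Give $T_pM\otimes\C$ its Hermitian product, and let $H_j$ be the eigenspace of $J$ for the eigenvalue $ij$. These spaces are mutually orthogonal, and $X-iY\in H_1$. Let $k=k(p)\geq1$ be the largest integer with $H_k\neq0$. Put $P=D_X-iD_Y$, so that $P^*=-(D_X+iD_Y)$. Then (3.2) gives
\begin{equation}
P(H_j)\subset H_{j+1},\qquad P^*(H_j)\subset H_{j-1},\qquad R(X,Y)=J+\tfrac i2\,(PP^*-P^*P).\tag{3.3}
\end{equation}

\head{Lemma 3.4.} {\it There is a constant $\ell_0>0$ such that $\ell\geq\ell_0$ on $M_0$. Moreover, if $k(p)\geq2$, then $\ell(p)\geq1$.}

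\head{Proof.} The operator $P$ vanishes on $H_k$. So $R(X,Y)$ preserves $H_k$ and acts on it as $i(k+\frac12PP^*)$. Since $PP^*$ is positive semidefinite, there is a nonzero $v\in H_k$ with
$$R(X,Y)v=i\lambda v,\qquad\lambda\geq k\geq1.$$
The curvature tensor of $M$ is bounded, so $\lambda\leq C\ell^2$ for a constant $C$ independent of $p$. This gives the first statement.

Assume that $k\geq2$. Then $v$ is orthogonal to $\bar v\in H_{-k}$, and also to $X,Y\in H_1\oplus H_{-1}$. After scaling $v=v_1+iv_2$, the real vectors $X/\ell$, $Y/\ell$, $v_1$, $v_2$ are therefore orthonormal, and $\lambda=|(X,Y,v_1,v_2)|$. We now use Berger's inequality \cite{Be}: if all sectional curvatures at a point lie in an interval of length $d$, then $|(u_1,u_2,u_3,u_4)|\leq\frac23d$ for any four orthonormal vectors at that point. Here $d=3$, and so
$$2\leq k\leq\lambda\leq2\ell^2.$$
\done

\head{II. The choice of the point.}

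\head{Lemma 3.5.} {\it There is a point of $M_0$ at which $\nabla_XX+\nabla_YY=0$.}

\head{Proof.} Along a unit speed geodesic of $M_0$, the field $X$ is a nowhere zero normal Jacobi field. Since $\sec\leq-1$, its length satisfies $\ell''\geq\ell\geq\ell_0$. Hence $\ell$ is a proper function on $M_0$, and it attains its minimum at some point $p$.

The function $u=|X|^2+|Y|^2$ on $M$ is invariant under the flow of $T$. So its gradient at $p$ lies in $\ker J=T_pM_0$. On $M_0$ we have $u=2\ell^2$, which is minimal at $p$. Therefore $\nabla u=0$ at $p$. Finally, $\nabla u=-2(\nabla_XX+\nabla_YY)$, because $X$ and $Y$ are Killing fields.\done

\head{III. End of the proof.}

\medskip
Let $p$ be the point given by Lemma 3.5. Since $[X,Y]=T$ vanishes at $p$, we can put
$$N_1=\nabla_XX=-\nabla_YY,\qquad N_2=\nabla_XY=\nabla_YX.$$
We must show that $N_1=N_2=0$. Suppose not. By (3.2) and the bound $\sec\leq-1$,
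\begin{align*}
-\ell^4\ \geq\ (X,Y,Y,X)&=\la JY,X\ra-\la D_YY,D_XX\ra+\la D_XY,D_YX\ra\\
&=-\ell^2+|N_1|^2+|N_2|^2\ >\ -\ell^2.
\end{align*}
Thus $\ell(p)<1$. On the other hand, by (3.3),
$$P(X-iY)=2(N_1-iN_2)$$
is a nonzero vector of $H_2$. So $k(p)\geq2$, and Lemma 3.4 gives $\ell(p)\geq1$. This contradiction establishes Theorem 3.\done

\end{document}
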